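\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\BV}{\mathbb V}
\newcommand{\bV}{\mathbf V}
\newcommand{\sM}{\mathsf M}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CN}{\mathcal N}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\operatorname{id}}
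\newcommand{\ev}{\operatorname{ev}}
\newcommand{\crit}{\mathrm{crit}}

\begin{document}

\title[The chiral algebra of $\CN=4$ Yang--Mills theory]
{The chiral algebra of $\CN=4$ Yang--Mills theory: the case of $SU(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The chiral algebra of $\CN=4$ super Yang--Mills theory with gauge group
$SU(N)$ is the relative semi-infinite cohomology of the $\beta\gamma$-system
on $\mathfrak{sl}_N$. Beem, Lemos, Liendo, Peelaers, Rastelli and van Rees
conjectured that it is generated by $N-1$ short multiplets of the small
$\CN=4$ superconformal algebra. We prove this for every $N$, and we compute
the character of each cohomology group. The proof treats the
$\beta\gamma$-system on matrices as a bimodule of critical level and uses the
description of spherical modules in terms of opers, due to Frenkel and
Gaitsgory.
\end{abstract}

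\maketitle

\section{Introduction}

A construction of \cite{B+} assigns a vertex superalgebra, called its chiral
algebra, to a four-dimensional superconformal field theory. For a gauge
theory the recipe is purely algebraic: it is the semi-infinite cohomology of
an affine Kac--Moody algebra with coefficients in a $\beta\gamma$-system. The
Euler characteristic of this cohomology, known as the Schur index, is an
explicit integral. The cohomology itself is much less accessible, because it
need not be concentrated in one degree. This paper is about the basic example,
the $\CN=4$ theory with gauge group $SU(N)$.

\subsection{The algebra}\label{algebra}

Let $\g=\mathfrak{sl}_N$ and $G=SL_N$, where $N\geq2$. Consider the
$\beta\gamma$-system formed by two even $\g$-valued fields $X,Y$ of weight
$\frac12$, and the ghost system formed by two odd $\g$-valued fields $b,c$ of
weights $1$ and $0$. The adjoint action on the $\beta\gamma$-system is
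generated by currents of twice the critical level, so there is a BRST
differential $Q$ with $Q^2=0$. The \emph{relative complex} consists of the
$G$-invariants in the vertex algebra generated by $X,Y,b,\pa c$. We denote its
cohomology by $\bV_N$. It is graded by weight, by cohomological degree
($\deg c=1$, $\deg b=-1$) and by charge ($1$ for $X$ and $-1$ for $Y$).

The seven fields
\begin{equation}\label{seven}
\tr X^2,\quad \tr XY,\quad \tr Y^2,\quad \tr Xb,\quad \tr Yb,\quad
\tr X\pa c,\quad \tr Y\pa c
\end{equation}
are cocycles. In cohomology they generate an action of the small $\CN=4$
superconformal algebra with central charge $-3(N^2-1)$; see
\cite[Sect.~5.3]{B+}. The fields $\tr X^k$ are cocycles as well. The
\emph{short multiplet} $\sM_k$ is the smallest subspace that contains
$\tr X^k$ and is stable under $\pa$ and under $a_{(0)}$ for $a$ in the list
\eqref{seven}. It is spanned by $4k$ fields and their derivatives.

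\subsection{The conjecture}

It was conjectured in \cite[Sect.~5.3]{B+} that the chiral algebra of an
$\CN=4$ theory is generated by the short multiplets of the basic invariant
polynomials of the gauge algebra. We prove the conjecture for $SU(N)$.

\medskip

\noindent{\bf Main Theorem.} {\em For every $N\geq2$, the vertex superalgebra
$\bV_N$ is strongly generated by the multiplets $\sM_2,\dots,\sM_N$.}

\medskip

The conjecture was tested in low weights in \cite{B+} and, more extensively,
by Chang, Lin and Wu \cite{CLW}, who relate it to the absence of
$\frac18$-BPS black holes. Its analogue for $N=\infty$ reduces to a
computation of cyclic homology \cite{CY,CG}. Bonetti, Meneghelli and Rastelli
\cite{BMR} proposed a free field model for $\bV_N$. Arakawa, Kuwabara and
M\"oller \cite{AKM} constructed a vertex algebra with the predicted associated
variety and free field realization, using the Hilbert scheme of points in the
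plane. Beem and Garner \cite{BG} developed a Hodge theory for BRST complexes
of this kind. These results do not exclude additional classes in $\bV_N$ that
cancel in the Euler characteristic. We know of no earlier proof of the Main
Theorem, and of no earlier formula for the individual cohomology groups for
general $N$.

\subsection{Bimodules of critical level}

Replace the $\beta\gamma$-system on $\g$ by the $\beta\gamma$-system $\CS$ on
all $N\times N$ matrices. This only multiplies the cohomology by a free field
algebra. The gain is that the adjoint currents become the sum of two commuting
families of currents, left and right, each of critical level. In the language
of physics, the theory is the class $\mathcal S$ theory of a torus with one
minimal puncture. The role of the critical level in class $\mathcal S$ was
observed in \cite{BPRR}, and Arakawa \cite{Ar} used it to construct the chiral
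algebras of genus zero.

Frenkel and Gaitsgory \cite{FG} analyzed the chiral differential operators on
$G$ as a bimodule of critical level, by decomposing it over the spectrum of
the center. They deduced that spherical modules are the same as sheaves on
unramified opers. The algebra $\CS$ is a partial compactification of their
bimodule, and the left and right actions of the center on it still agree. We
call bimodules with this property \emph{central}. Our main tool is that
\emph{semi-infinite cohomology, with all its degrees taken together, is an
exact functor on central bimodules}. One may view this as a
Hochschild--Kostant--Rosenberg theorem for unramified opers. In a
finite-dimensional setting, Langlands duality was used in a comparable way by
Li, Nadler and Yun \cite{LNY} to compute functions on the commuting stack.

\subsection{Some corollaries}

The algebra $\bV_N$ is simple, so the Main Theorem identifies it with the
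simple quotient of the large $N$ algebra of single-trace operators, taken at
parameter $N$. In particular, $\bV_2$ is the simple small $\CN=4$ algebra of
central charge $-9$, which was studied in \cite{Ad}.

Exactness also determines the character. Let $q$, $y$ and $\zeta$ record
weight, cohomological degree and charge, with no signs inserted. Put
$p=q^{1/2}\zeta$ and $\vartheta(u)=\prod_{n\geq0}(1-uq^n)(1-u^{-1}q^{n+1})$.
Then
\begin{equation}\label{character}
\ch\bV_N=\frac{\vartheta(p)}{p^{\binom N2}\,\vartheta(p^N)}
\sum_S\ \prod_{s\in S\setminus\{0\}}\frac{p^s}{1-q^s}\
\prod_{n\geq1}\left(\frac{(1+yq^n)(1+y^{-1}q^n)}{(1-q^n)^2}\right)^{c_n(S)}.
\end{equation}
Here $S$ runs over the $N$-element subsets of $\Z$ that contain $0$, and
$$c_n(S)=N-1-\#\{s\in S\mid s+n\in S\}.$$
At $y=-1$ this is the Schur index, for which formulas of this shape go back to
\cite{BDF}.

We do not treat other gauge groups, and we do not determine the associated
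variety of $\bV_N$.

\subsection{Structure of the proof}

Each generator of the center gives rise to two odd fields, which act on the
cohomology of any central bimodule. Their anticommutator is the Poisson
bracket on opers. In Sect.~2 we deduce from \cite{FG} that the cohomology of
an irreducible central bimodule is a Fock module for these fields, and that
this forces exactness. In Sect.~3 we use exactness to show that the cohomology
of $\CS$ is generated by the center, the odd fields, $\tr X$ and $\tr Y$. In
Sect.~4 we check that these generators come from the large $N$ algebra, which
gives the Main Theorem.

\section{Semi-infinite cohomology of central bimodules}

In this section $\g$ is any simple Lie algebra, $r$ is its rank, and $G$ is
the corresponding simply-connected group.

\subsection{Notation}

Let $V^\la$ be the irreducible $G$-module with highest weight $\la$, and
$V^{\la^*}$ its dual. Let $\BV^\la$ be the Weyl module of critical level
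induced from $V^\la$. We grade it so that $V^\la$ has weight $0$. The module
$\BV=\BV^0$ is a vertex algebra. For a homogeneous field $a$, we write $a_n$
for the mode that lowers weights by $n$. We also write
$[a_ua']=\sum_{j\geq0}u^j a_{(j)}a'/j!$.

By \cite{FF}, the center $\fz$ of $\BV$ is a free differential algebra on
homogeneous elements $P_1,\dots,P_r$. For $\mathfrak{sl}_N$ their weights are
$2,\dots,N$. The modes $P_{i,n}$ topologically generate the center $\fZ$ of
the completed enveloping algebra. The Chevalley involution of $\g$ induces an
involution $\tau$ of $\fz$, and it exchanges $\BV^\la$ and $\BV^{\la^*}$.

Fix a non-zero invariant form $\kappa_0$. If $\tilde P,\tilde P'$ are lifts of
$P,P'\in\fz$ to the level $\kappa_\crit+\hbar\kappa_0$, then
$[\tilde P_u\tilde P']=\hbar\{P_uP'\}$ modulo $\hbar^2$. This defines the
Poisson structures on $\fz$ and $\fZ$.

\subsection{Spherical modules}

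Put
$$c_{\la,n}=r-\#\{\alpha>0\mid\langle\la+\rho,\check\alpha\rangle=n\},
\qquad n\geq1.$$
Note that $c_{\la^*,n}=c_{\la,n}$. We use the following results. Part (1) is
contained in \cite{FG6}. Parts (2) and (3) are the two corollaries of the main
theorem of \cite{FG}, together with the description of the normal bundle in
Sect.~2 of that paper. All the maps commute with loop rotation.

\begin{thm}[Frenkel--Gaitsgory]\label{FG}\hfill

\noindent{\em(1)} The image $\fz^\la$ of $\fZ$ in $\End\BV^\la$ is a graded
polynomial algebra with $c_{\la,n}$ generators of weight $n$, and $\BV^\la$ is
free over it. The subschemes $\operatorname{Spec}\fz^\la$ of
$\operatorname{Spec}\fZ$ are pairwise disjoint.

\noindent{\em(2)} Let $\chi_\la:\fZ\to\fz^\la\to\C$ be the graded character.
Then $L_\la=\BV^\la\otimes_{\fz^\la}\C$ is irreducible.

\noindent{\em(3)} Let $\CN^\la$ be the normal bundle of
$\operatorname{Spec}\fz^\la$ in the ind-scheme of unramified opers. Then
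$$H^\bullet(\g[[t]],\g;V^{\la^*}\otimes\BV^\la)\simeq
\Lambda^\bullet_{\fz^\la}(\CN^\la),$$
and the map $df\mapsto\{f,\cdot\}$ is an isomorphism
$\Omega^1(\fz^\la)\simeq\CN^\la$.
\end{thm}

The character $\chi_\la$ vanishes on homogeneous elements of non-zero degree.
By (1), its values on the zero modes $P_{i,0}$ therefore determine $\la$.

We also need the algebra $\CD$ of chiral differential operators on $G$ at the
critical level. It is generated by $\mathcal O_G$ and a copy
$\mathfrak l(\BV)$ of $\BV$, and it contains a second copy $\mathfrak r(\BV)$
commuting with the first. Two of its properties are the starting point of
\cite{FG}. The first is that
\begin{equation}\label{two}
\mathfrak l(P)=\mathfrak r(\tau P),\qquad P\in\fz .
\end{equation}
The second, proved in \cite{AG}, is that $\CD$ is universal. Namely, for a
spherical module $M$, the relative semi-infinite cohomology of
$\CD\otimes M$, formed using $\mathfrak r$, is functorially isomorphic to $M$,
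with $\hg$ acting through $\mathfrak l$.

\subsection{Central bimodules}

By a \emph{bimodule} we mean a $\frac12\Z$-graded module over two commuting
copies of $\hg$ at the critical level, whose grading is bounded below and has
finite-dimensional components. Sub-bimodules are always graded. Superscripts
$L$ and $R$ refer to the two actions. A bimodule is \emph{central} if the
fields $P^L$ and $(\tau P)^R$ act on it in the same way for all $P\in\fz$.

A vector is \emph{singular} if the positive modes of both copies of $\hg$ kill
it. Comparing the zero modes of the center, we obtain:
\begin{equation}\label{types}
\begin{gathered}
\text{in a central bimodule, the singular vectors form}\\
\text{a sum of $G\times G$-modules }V^\la\otimes V^{\la^*}=\End V^\la .
\end{gathered}
\end{equation}
By Theorem~\ref{FG}(2), the irreducible central bimodules are thus the shifts
of $E_\la=L_\la\otimes L_{\la^*}$.

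Given a bimodule $M$ and a number $\Delta$, there is a finite filtration of
$M$ each of whose subquotients is irreducible or vanishes in weights
$\leq\Delta$. This follows by induction on the total dimension in those
weights. For central $M$, let $m_\la(M)$ be the series in $q$ in which the
coefficient of $q^d$ is the multiplicity of $E_\la$ shifted by $d$.

Let $\CF$ be the vertex algebra generated by the ghosts $b$ and $\pa c$. The
relative semi-infinite complex of $M$ for the diagonal action of $\hg$ is
$$C(M)=(M\otimes\CF)^G .$$
We denote its total cohomology by $H(M)$. Each weight space of $C(M)$ is
finite-dimensional. If $d$ is the lowest weight of $M$, then $H(M)_d=M_d^G$.
The complex $\CU=C(\BV\otimes\BV)$ is a DG vertex algebra, and $C(M)$ is a DG
module over it.

\begin{prop}\label{odd}
There exist $\xi_i\in\CU^1$ and $\eta_i\in\CU^{-1}$, of the same weight as
$P_i$, such that
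$$Q\xi_i=0,\qquad Q\eta_i=P_i^L-(\tau P_i)^R,$$
and such that, modulo coboundaries in $\CU$,
\begin{equation}\label{clifford}
[{\xi_i}_u\xi_j]=0,\qquad [{\eta_i}_u\eta_j]=0,\qquad
[{\xi_i}_u\eta_j]=-\{{P_i}_uP_j\}^L .
\end{equation}
\end{prop}

On a central bimodule the modes of $\xi_i$ and $\eta_i$ anticommute with $Q$.
They therefore act on $H(M)$, functorially in $M$, and they anticommute with
connecting homomorphisms. Here is the main result of this section.

\begin{thm}\label{exact}\hfill

\noindent{\em(1)} The functor $H$ is exact on central bimodules.

\noindent{\em(2)} For a central bimodule $M$,
$$\ch H(M)=\sum_\la m_\la(M)\,F_\la,\qquad
F_\la=\prod_{n\geq1}\big((1+yq^n)(1+y^{-1}q^n)\big)^{c_{\la,n}} .$$

\noindent{\em(3)} If a central bimodule $M$ is generated by its lowest weight
space $M_d$, then $H(M)$ is generated by $M_d^G$ under the modes of
$P_i,\xi_i,\eta_i$.
\end{thm}

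\subsection{Proof of Proposition \ref{odd}}

We first recall the semi-infinite Shapiro lemma. For a graded module $M'$ of
critical level, the cochains without $b$ that take values in
$V^\la\otimes M'$ form a subcomplex of $C(\BV^\la\otimes M')$. Its inclusion
induces an isomorphism
\begin{equation}\label{shapiro}
H^\bullet(\g[[t]],\g;V^\la\otimes M')\simeq H^\bullet(\BV^\la\otimes M').
\end{equation}
Indeed, filter by the number of $c$'s. The first differential computes the
homology of $t^{-1}\g[t^{-1}]$ with coefficients in a free module, whose
generators are the cochains of the subcomplex.

In particular, $\CU$ has no cohomology in negative degrees, and
$H^0(\CU)=\fz^R$. So for $P\in\fz$ there is a unique $\sigma P\in\fz$ such
that $P^L-(\sigma P)^R$ is a coboundary.

We identify $\sigma$ using the universal object. Let $P$ act on the cohomology
of $\CD\otimes\BV$, which is $\BV$, through the second factor. By
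universality, this is the same as the action of
$\mathfrak l(P)=\mathfrak r(\tau P)$. By the definition of $\sigma$, the
latter is the action of $\sigma\tau P$ through the second factor. Hence
$\sigma\tau P=P$, that is, $\sigma=\tau$. This gives the elements $\eta_i$.

The elements $\xi_i$ come from varying the level, as in \cite{FT}. Let
$\CU_\hbar$ be the complex defined like $\CU$, but with the levels
$\kappa_\crit+\hbar\kappa_0$ and $\kappa_\crit-\hbar\kappa_0$. It is free over
$\C[\hbar]$. Choose homogeneous $G$-invariant lifts $\tilde P_i$ of $P_i$ to
the first factor, $\tilde P'_i$ of $\tau P_i$ to the second factor, and
$\tilde\eta_i$ of $\eta_i$. Then
$$Q\tilde P_i=\hbar\tilde\xi_i,\qquad
Q\tilde\eta_i=\tilde P_i-\tilde P'_i+\hbar R_i$$
for some $\tilde\xi_i$ and $R_i$. We have $Q\tilde\xi_i=0$, and we let $\xi_i$
be the reduction of $\tilde\xi_i$ modulo $\hbar$.

Since $P_i^L$ is central in $\CU$, the bracket of $\tilde P_i$ with any
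element of $\CU_\hbar$ is divisible by $\hbar$. Apply $Q$ to
$\hbar^{-1}[{\tilde P_i}{}_u\tilde\xi_j]$ and to
$\hbar^{-1}[{\tilde P_i}{}_u\tilde\eta_j]$, and set $\hbar=0$. The results are
$$[{\xi_i}_u\xi_j]\qquad\text{and}\qquad
[{\xi_i}_u\eta_j]+\{{P_i}_uP_j\}^L ,$$
which are therefore coboundaries. Finally, $[{\eta_i}_u\eta_j]$ is a cocycle,
because $Q\eta_i$ and $Q\eta_j$ are central. It has degree $-2$, so it is a
coboundary. \qed

\subsection{The irreducible case}

Let $v_\la\in H^0(E_\la)$ be the class of $\id\in\End V^\la$.

\begin{prop}\label{fock}
The space $H(E_\la)$ has character $F_\la$, and it is generated by $v_\la$
under the negative modes of the $\xi_i$ and $\eta_i$. Every vector killed by
all their positive modes is a multiple of $v_\la$.
\end{prop}

\begin{proof}
We bound the character from above, and then exhibit a Fock module that attains
the bound.

Let $C_\la$ be a graded space of generators of $\fz^\la$. By
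Theorem~\ref{FG}(1), the Koszul complex $\BV^\la\otimes\Lambda(C_\la)$ is a
resolution of $L_\la$. By \eqref{shapiro} and Theorem~\ref{FG}(3),
$H(\BV^\la\otimes\BV^{\la^*})$ is the free $\fz^{\la^*}$-module on
$\Lambda(C_{\la^*})$, with $C_{\la^*}$ in degree $1$. Resolving $L_{\la^*}$,
we get $H(\BV^\la\otimes L_{\la^*})\simeq\Lambda(C_{\la^*})$. Resolving
$L_\la$, we get a spectral sequence from
$\Lambda(C_\la)\otimes\Lambda(C_{\la^*})$ to $H(E_\la)$, with $C_\la$ in
degree $-1$. It is finite in each weight. Hence $\ch H(E_\la)\leq F_\la$,
coefficient by coefficient.

By \eqref{clifford}, the modes acting on $H(E_\la)$ satisfy the
anticommutation relations
$$[\xi_{i,m},\xi_{j,n}]=[\eta_{i,m},\eta_{j,n}]=0,\qquad
[\xi_{i,m},\eta_{j,n}]=-\chi_\la(\{P_{i,m},P_{j,n}\}).$$
The last scalar vanishes unless $m+n=0$. We claim that for $n\geq1$ the matrix
$$\Pi_n=\big(\chi_\la(\{P_{i,n},P_{j,-n}\})\big)_{i,j}$$
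has rank at least $c_{\la,n}$. The modes $P_{j,-n}$ span the weight $n$ part
of the cotangent space of $\operatorname{Spec}\fz^\la$ at $\chi_\la$, which
has dimension $c_{\la,n}$. Let $f$ be a combination of these modes with
non-zero image there. By Theorem~\ref{FG}(3), the vector field $\{f,\cdot\}$
does not vanish at $\chi_\la$. So $\chi_\la(\{P_{i,m},f\})\neq0$ for some $i$
and $m$, and necessarily $m=n$. This proves the claim.

For each $n\geq1$ we can therefore choose $c_{\la,n}$ combinations of the
$\xi_{j,-n}$ together with dual combinations of the $\eta_{i,n}$. By
skew-symmetry, we can do the same with $\xi$ and $\eta$ exchanged. These
operators generate a Clifford algebra. The positive modes kill $v_\la$, since
it has the lowest weight. So $v_\la$ generates a Fock module, and its
character is $F_\la$. By the upper bound, this Fock module is all of
$H(E_\la)$. The remaining assertions hold in any Fock module.
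\end{proof}

\subsection{Proof of Theorem \ref{exact}}

Fix $\Delta$. Take a filtration $0=M_0\subset M_1\subset\dots\subset M_k=M$
whose subquotients are irreducible or vanish in weights $\leq\Delta$. We show
by induction on $j$ that the connecting map
$$\delta_j:H(M_{j+1}/M_j)\to H(M_j)$$
is zero in weights $\leq\Delta$.

We may assume that $M_{j+1}/M_j$ is a shift of some $E_\la$, with lowest
weight at most $\Delta$. The class $\delta_j(v_\la)$ has degree $1$ and is
killed by all positive modes of the $\xi_i$ and $\eta_i$. By induction, in
weights $\leq\Delta$ the space $H(M_j)$ is filtered with subquotients
$H(M_l/M_{l-1})$, $l\leq j$. If $\delta_j(v_\la)$ were non-zero, its leading
term would be a non-zero vector of degree $1$ in one of these subquotients,
killed by the positive modes. Proposition~\ref{fock} excludes this. Hence
$\delta_j(v_\la)=0$. Since $v_\la$ generates $H(M_{j+1}/M_j)$, we get
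$\delta_j=0$.

This proves (2). It follows that $\ch H$ is additive on short exact sequences
of central bimodules. So all connecting maps vanish, which is (1).

To prove (3), let $\mathfrak m$ be the span of the modes $P^L_{i,n}$ with
$n<0$. They act by bimodule endomorphisms, so (1) gives
$H(\mathfrak mM)=\mathfrak mH(M)$ and
$$H(M)/\mathfrak mH(M)\simeq H(M/\mathfrak mM).$$
By \eqref{types}, $M$ is a quotient of a sum of bimodules
$\BV^\la\otimes\BV^{\la^*}$, shifted by $d$. Since $M$ is central,
$M/\mathfrak mM$ is a sum of bimodules $E_\la$, shifted by $d$. By
Proposition~\ref{fock}, its cohomology is generated by $M_d^G$. Now (3)
follows by induction on the weight. \qed

\section{The $\beta\gamma$-system on matrices}

In this section we find generators for the cohomology of $\CS$. From now on
$\g=\mathfrak{sl}_N$, and $X,Y$ are $\mathfrak{gl}_N$-valued fields unless
stated otherwise.

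\subsection{The bimodule structure}

The group $G\times G$ acts on matrices by left and right multiplication. This
gives two commuting families of currents in $\CS$. Each family is the sum of
$N$ copies of the level $-1$ currents of the standard representation, so it
has the critical level $-N$. Thus $\CS$ is a bimodule. The diagonal action is
the adjoint one, and hence
\begin{equation}\label{split}
H(\CS)=\bV_N\otimes\CS_0,
\end{equation}
where $\CS_0$ is the $\beta\gamma$-system generated by $\tr X$ and $\tr Y$.

\begin{lem}\label{central}
The bimodule $\CS$ is central.
\end{lem}

\begin{proof}
In this proof we give $X$ weight $0$ and $Y$ weight $1$. The
$\beta\gamma$-system localizes in the \'etale topology on the space of
matrices $X$. So $\CS$ embeds into the algebra $\CS'$ of its sections over
$G\times\mathbb G_m$, which maps to matrices by $(g,\delta)\mapsto\delta g$.
Functions on $G$ and the left currents satisfy the defining relations of
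$\CD$. This gives a homomorphism $\CD\to\CS'$. By \eqref{two}, it is enough to
show that it takes $\mathfrak r(x)$ to the right current $x^R$ for all
$x\in\g$.

The difference $e_x=x^R-\mathfrak r(x)$ has weight $1$. Both of its terms act
on functions on $G\times\mathbb G_m$ by the same vector field. Therefore $e_x$
is a $1$-form. It commutes with the left currents, so it is invariant under
left translations and vanishes on the vector fields along $G$. Hence it is
pulled back from $\mathbb G_m$, and right translations fix it. But
$x\mapsto e_x$ is equivariant for right translations, and $\g$ has no trivial
quotient. So $e_x=0$.
\end{proof}

It follows that the images of the $\eta_i$ in $C(\CS)$ are cocycles.

\begin{thm}\label{weak}
The vertex algebra $H(\CS)$ is generated by $\tr X$, $\tr Y$ and the classes
of the $P_i^L$, $\xi_i$ and $\eta_i$.
\end{thm}

\subsection{Strategy of the proof}

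Let $A\subset H(\CS)$ be the subalgebra generated by these classes. By
Theorem~\ref{exact}(1), the cohomology of a sub-bimodule of $\CS$ is a
subspace of $H(\CS)$, and $H(M_1+M_2)=H(M_1)+H(M_2)$. So there is a largest
sub-bimodule $M\subset\CS$ with $H(M)\subset A$. By Theorem~\ref{exact}(3),
$M$ contains the sub-bimodule generated by the vacuum.

We will show that $M$ is stable under all modes of the entries of $X$. The
same argument applies to $Y$. Then $M=\CS$, and the theorem follows.

\subsection{Proof of Theorem \ref{weak}}

Let $W$ be the span of the entries of $X$. As a $G\times G$-module it is
$\End V$, where $V$ is the standard representation or its dual, and $\tr X$
corresponds to $\id_V$. For a mode $x_k$ of a left or right current,
\begin{equation}\label{primary}
[x_k,a_{(n)}]=(xa)_{(n+k)},\qquad a\in W .
\end{equation}

Suppose that $M$ is not stable. Let $d$ be the least weight such that
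$W_{(n)}M_d\not\subset M$ for some $n$, and take the largest such $n$.
Consider the non-zero map of $G\times G$-modules
$$\phi:W\otimes M_d\to\CS/M,\qquad a\otimes m\mapsto a_{(n)}m .$$

The image of $\phi$ consists of singular vectors. Indeed, for $k>0$ both terms
of
$$x_ka_{(n)}m=a_{(n)}x_km+(xa)_{(n+k)}m$$
lie in $M$: the first by the choice of $d$, and the second by the choice of
$n$.

Let $M'\subset M$ be the sub-bimodule generated by the weights less than $d$.
The space $M'_d$ is spanned by vectors $x_{-k}m'$, where $k>0$ and $m'\in M$
has weight less than $d$. By \eqref{primary} and the choice of $d$, the map
$\phi$ kills $W\otimes M'_d$. So $\phi$ is defined on $W\otimes(M/M')_d$.

The space $(M/M')_d$ is the lowest weight space of $M/M'$. By \eqref{types},
it has a summand $\End V^\la$ such that $\phi$ is non-zero on
$$W\otimes\End V^\la=\End(V\otimes V^\la).$$
Let $E$ be the image of this space. By the Pieri rule, $V\otimes V^\la$ is a
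sum of pairwise non-isomorphic modules $V^\mu$. By \eqref{types}, $\phi$ kills
$\operatorname{Hom}(V^\mu,V^{\mu'})$ for $\mu\neq\mu'$. Thus $\phi$ identifies
$E$ with $\bigoplus_{\mu\in I}\End V^\mu$ for a non-empty set $I$, and
\begin{equation}\label{identity}
\phi(\id_V\otimes\id_{V^\la})=\sum_{\mu\in I}\id_{V^\mu}.
\end{equation}

By exactness, the class $\id_{V^\la}\in H(M/M')_d$ lifts to a class
$h\in H(M)_d\subset A$. A cocycle representing $h$ is the sum of a vector of
$M_d$ lifting $\id_{V^\la}$ and of terms containing ghosts. The components in
$M$ of the latter terms have weight less than $d$, so $(\tr X)_{(n)}$ maps
them into $M$. Hence the image of $(\tr X)_{(n)}h\in A$ in $H(\CS/M)$ is the
class \eqref{identity}.

Let $\bar A$ be the image of $A$ in $H(\CS/M)$. It is stable under the modes
of $P_i,\xi_i,\eta_i$. The zero modes of the $P_i$ separate the weights $\mu$,
so $\bar A$ contains $\id_{V^\mu}$ for each $\mu\in I$. These vectors span
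$E^G$. Let $K\subset\CS/M$ be the sub-bimodule generated by $E$. Its lowest
weight space is $E$, so $H(K)\subset\bar A$ by Theorem~\ref{exact}(3). The
preimage $\tilde K$ of $K$ in $\CS$ then satisfies
$$H(\tilde K)\subset A+H(M)=A.$$
This contradicts the maximality of $M$. \qed

\section{Single-trace operators}

In this section we compare $H(\CS)$ with its large $N$ version, and derive the
results stated in the Introduction.

\subsection{The stable complex}

For $n\ge 2$, let $\CC_n$ be the relative complex defined as in
Sect.~\ref{algebra}, but with all four fields $\mathfrak{gl}_n$-valued. The
traces of the ghosts split off and are killed by $Q$. So
\begin{equation}\label{split2}
H(\CC_N)=H(\CS)\otimes\CF_0=\bV_N\otimes\CS_0\otimes\CF_0,
\end{equation}
where $\CF_0$ is generated by $\tr b$ and $\tr\pa c$.

Call $\pa^iX$, $\pa^iY$, $\pa^ib$ and $\pa^{i+1}c$, for $i\geq0$, the
\emph{letters}. Let $\CT$ be the free supercommutative algebra on the space of
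non-empty cyclic words in the letters, with the usual sign rule. Taking traces
and Wick ordering gives a map $\ev_n:\CT\to\CC_n$. By the fundamental theorems
of invariant theory, $\ev_n$ is surjective, and it is injective on the span of
the monomials with at most $n$ letters.

By Wick's theorem, the products $a_{(j)}a'$ and the differential in $\CC_n$
are given on traces by formulas whose coefficients are polynomials in $n$.
These formulas satisfy the axioms of a DG vertex superalgebra for all large
$n$, and hence identically in $n$. We give $\CT$ the structure obtained by
substituting $n=N$. Then $\ev_N$ is a homomorphism. The multiplets $\sM_k$,
$k\geq1$, are defined in $\CT$ as in Sect.~\ref{algebra}, and they consist of
cocycles.

The Main Theorem will follow from two statements. The first is known
\cite{B+,CY,CG}, and we include a proof for completeness.

\begin{prop}\label{stable}
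The vertex algebra $H(\CT)$ is strongly generated by the $\sM_k$, $k\geq1$.
\end{prop}

\begin{prop}\label{onto}
The map $H(\CT)\to H(\CC_N)$ is surjective.
\end{prop}

\subsection{Proof of Proposition \ref{stable}}

Filter $\CT$ by the number of letters. We have $Q=Q_++Q_-$, where $Q_\pm$
changes this number by $\pm1$. The operator $Q_+$ comes from single
contractions, and it is a derivation of the supercommutative algebra $\CT$.

Put $R=\C[t]\otimes\Lambda[\theta_1,\theta_2]$. We regard the letters as the
Taylor coefficients of
$$\Psi=c+\theta_1X+\theta_2Y+\theta_1\theta_2b,$$
the constant term of $c$ being omitted. With suitable normalizations of the
fields, $Q_+\Psi=\Psi^2$. So the cyclic words form the graded dual of the
reduced cyclic complex of $R$, and $H(\CT,Q_+)$ is the free supercommutative
algebra on its cohomology.

The algebra $R$ is free supercommutative. Therefore the map
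$$a_1\otimes\dots\otimes a_k\mapsto da_1\cdots da_k$$
identifies the reduced cyclic homology of $R$ in degree $k-1$ with the space
$Z^k$ of closed $k$-forms \cite[Sects.~3.2 and 5.4]{L}. Its transpose embeds
the graded dual of $Z^k$ into the words with $k$ letters. The word $\tr X^k$
corresponds to the coefficient of $(d\theta_1)^k$ at the origin.

The operator $\pa$ and the operators $a_{(0)}$, for $a$ in \eqref{seven}, act
by linear substitutions of letters. Up to scalars, they are induced by the
vector fields
$$\pa_t,\qquad \mathfrak{sl}_2\subset\operatorname{span}(\theta_i\pa_{\theta_j}),
\qquad \pa_{\theta_i},\qquad \theta_i\pa_t .$$
So $\sM_k$ is a subspace of the dual of $Z^k$. Its annihilator $K\subset Z^k$
is stable under these vector fields. Using $\mathfrak{sl}_2$, we see that the
terms without $dt$ in any $\omega\in K$ vanish at the origin. Using
translations, we see that they vanish identically. Thus
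$\omega=dt\cdot\alpha$, with $\alpha$ free of $dt$. The Lie derivative of
$\omega$ along $\theta_1\pa_t$ also lies in $K$, and its part without $dt$ is
$\pm d\theta_1\cdot\alpha$. So $\alpha=0$ and $K=0$. Hence $\sM_k$ is the
whole dual of $Z^k$. (The kernel of $\pa_t$ on $Z^k$ has dimension
$(2k+1)+(2k-1)$, which accounts for the $4k$ fields in the Introduction.)

It follows that $H(\CT,Q_+)$ is spanned by products of elements of the
$\sM_k$. Each such product is the leading term of a normally ordered product,
which is a $Q$-cocycle. The leading term of any $Q$-cocycle is a
$Q_+$-cocycle. So we can lower its number of letters by subtracting such
normally ordered products and a coboundary. The proposition follows by
induction. \qed

\subsection{Proof of Proposition \ref{onto}}

The image of $H(\CT)$ is a vertex subalgebra, and it contains $\tr X$,
$\tr Y$, $\tr b$ and $\tr\pa c$. By Theorem~\ref{weak} and \eqref{split2}, it
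remains to lift $P_i^L$, $\xi_i$ and $\eta_i$ to cocycles in $\CT$.

Let $\CU_n$ be the complex $\CU$ for $\mathfrak{sl}_n$. Identify the vacuum
modules with symmetric algebras by symmetrization. Then $\CU_n$ is spanned by
products of traces of words of length at least $2$ in the derivatives of four
traceless matrices: the two currents $J^L,J^R$, and $b,\pa c$. Let
$\CU^{\mathrm{st}}$ be the space of formal products of such traces. The
differential of $\CU_n$ and the map $\CU_n\to\CC_n$ are computed by
contracting indices, so their coefficients are Laurent polynomials in $n$.
Substituting $n=N$, we obtain a commutative square of complexes
$$\begin{array}{ccc}
\CU^{\mathrm{st}}&\overset{\iota}\longrightarrow&\CT\\
\downarrow&&\downarrow\\
\CU_N&\longrightarrow&\CC_N .
\end{array}$$

Every letter of $\CU^{\mathrm{st}}$ has weight at least $1$. Hence the left
vertical map is an isomorphism in weights $\leq N$. The elements $P_i^L$,
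$(\tau P_i)^R$, $\xi_i$ and $\eta_i$ have weights $\leq N$. So they lift
uniquely to $\CU^{\mathrm{st}}$, and the lifts, which we denote by the same
symbols, satisfy
$$QP_i^L=0,\qquad Q\xi_i=0,\qquad Q\eta_i=P_i^L-(\tau P_i)^R .$$
Thus $\iota(P_i^L)$ and $\iota(\xi_i)$ are cocycles. To see that
$\iota(\eta_i)$ is a cocycle, we must show that
$D_i=\iota(P_i^L)-\iota((\tau P_i)^R)$ is zero.

A product of traces that involves only $J^L$, or only $J^R$, is invariant
under $GL_n\times GL_n$ for every $n$. So $D_i$ is a combination of products
of traces of words in which derivatives of $X$ alternate with derivatives of
$Y$. Since its weight is at most $N$, each monomial contains $k\leq N$ letters
of each kind. After polarization, such monomials are indexed by pairs of
permutations in $S_k$, one for each factor of $GL_N\times GL_N$. For $k\leq N$
the permutations are linearly independent in $\End((\C^N)^{\otimes k})$. So
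$\ev_N$ is injective on the span of these monomials. By Lemma~\ref{central} we
have $\ev_N(D_i)=0$, and therefore $D_i=0$. \qed

\subsection{Completion of the proof of the Main Theorem}

Let $B$ be a vertex superalgebra graded by $\frac12\Z_{\geq0}$, with $B_0=\C$,
and let $B_+$ be its part of positive weight. Let $C_1(B)$ be the span of the
vectors $\pa a$ and $a_{(-1)}a'$, for $a,a'\in B_+$. A graded subspace
$U\subset B_+$ strongly generates $B$ if and only if $B_+=U+C_1(B)$. This is
proved in \cite{KL} by an induction on the weight, which applies equally to
superalgebras.

By Propositions~\ref{stable} and~\ref{onto},
$$H(\CC_N)_+=\sum_{k\geq1}\sM_k+C_1(H(\CC_N)).$$
Project the right-hand side of \eqref{split2} onto $\bV_N$, using the
coefficient of the vacuum in $\CS_0\otimes\CF_0$. This projection takes $C_1$
into $C_1$. It commutes with the operators that define the multiplets, and it
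takes $\tr X^k$ to the trace of the $k$-th power of the traceless part of $X$.
Returning to the traceless fields of the Introduction, we obtain
$$(\bV_N)_+=\sum_{k\geq2}\sM_k+C_1(\bV_N).$$

For $k>N$, the field $\tr X^k$ is a polynomial without linear or constant
terms in $\tr X^2,\dots,\tr X^N$. So it lies in $C_1(\bV_N)$. The operators
that define $\sM_k$ are derivations of all the products, and they do not lower
weights. Hence they preserve $C_1(\bV_N)$, and $\sM_k\subset C_1(\bV_N)$ for
$k>N$. Therefore $\sM_2,\dots,\sM_N$ strongly generate $\bV_N$. \qed

\begin{cor}
The algebra $\bV_N$ is simple, and $H(\CC_N)$ is the simple graded quotient of
$H(\CT)$. In particular, $\bV_2$ is the simple small $\CN=4$ algebra of
central charge $-9$.
\end{cor}

\begin{proof}
Simplicity follows from the usual Poincar\'e duality \cite{FGZ}. The free
fields carry a non-degenerate invariant bilinear form, which stays
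non-degenerate on $G$-invariants. The differential is a derivation commuting
with the Virasoro algebra, so it is self-adjoint up to sign. Weight spaces are
finite-dimensional, so the form descends to a non-degenerate form on
cohomology. The cohomology is conformal, and its part of weight $0$ is $\C$.
Hence every non-zero ideal contains the vacuum. The other assertions follow
from Proposition~\ref{onto} and the Main Theorem.
\end{proof}

\subsection{Computation of characters}

It remains to prove \eqref{character}. The components of $\CS$ of fixed charge
are central bimodules, so we may include $\zeta$ in the series $m_\la(\CS)$.
We read these series off from the character of $\CS$.

Let $x,x'$ be elements of the maximal torus of $G$, and put
$$\Phi(x)=\prod_{n\geq1}(1-q^n)^{1-N}\prod_{i\neq j}(1-q^nx_i/x_j)^{-1},
\qquad Z_\la=\prod_{n\geq1}(1-q^n)^{-c_{\la,n}} .$$
Let $s_\la$ be the character of $V^\la$. By Theorem~\ref{FG}(1), the character
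of $L_\la$ is $s_\la\Phi/Z_\la$. Hence
\begin{equation}\label{expand}
\frac{1}{\Phi(x)\Phi(x')\prod_{i,j}\vartheta(px_i/x'_j)}
=\sum_\la \frac{m_\la(\CS)}{Z_\la^{2}}\,s_\la(x)\,s_\la(x'^{-1}).
\end{equation}

We expand the left-hand side using two classical identities, those of
Frobenius and Kronecker:
\begin{gather*}
\det\left[\frac{\vartheta(ua_ia'_j)}{\vartheta(u)\vartheta(a_ia'_j)}\right]
=\frac{\vartheta(u\prod_ia_ia'_i)}{\vartheta(u)}\cdot
\frac{\prod_{i<j}a_ja'_j\,\vartheta(a_i/a_j)\vartheta(a'_i/a'_j)}
{\prod_{i,j}\vartheta(a_ia'_j)},\\
\frac{\vartheta(uv)}{\vartheta(u)\vartheta(v)}\prod_{n\geq1}(1-q^n)^2
=\sum_{s\in\Z}\frac{v^s}{1-uq^s},\qquad |q|<|v|<1 .
\end{gather*}
Take $a_i=px_i$ and $a'_j=1/x'_j$, and expand the determinant by the
Cauchy--Binet formula. The left-hand side of \eqref{expand} becomes
$$\frac{\vartheta(u)}{p^{\binom N2}\vartheta(up^N)\prod_{n\geq1}(1-q^n)^2}
\sum_{S}\ \prod_{s\in S}\frac{p^s}{1-uq^s}\ s_{\la(S)}(x)\,s_{\la(S)}(x'^{-1}).$$
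Here $S$ runs over all $N$-element subsets of $\Z$. The weight $\la(S)$ is the
one for which $\la(S)+\rho$ is $S$, arranged in decreasing order, up to
translation.

Now let $u\to1$. Since $\vartheta(u)/(1-u)$ tends to $\prod_n(1-q^n)^2$, only
the sets containing $0$ survive. We obtain
$$m_\la(\CS)=\frac{Z_\la^2}{p^{\binom N2}\vartheta(p^N)}
\sum_{S\ni0,\ \la(S)=\la}\ \prod_{s\in S\setminus\{0\}}\frac{p^s}{1-q^s}.$$
We have $c_{\la(S),n}=c_n(S)$ and $\ch\CS_0=1/\vartheta(p)$. Formula
\eqref{character} now follows from Theorem~\ref{exact}(2) and \eqref{split}.
\qed

\end{document}
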